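\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fii}{\mathfrak{i}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
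\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\Ein}{\mathbf{Ein}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title[Lattice actions on closed Cartan geometries]{An embedding theorem for higher-rank lattice actions on closed Cartan geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in a higher-rank simple Lie group $G$, with an unbounded action on a closed manifold $M$ preserving a smooth Cartan geometry of algebraic type. We prove that $\g$ embeds in the algebra of formal Killing fields at some point of every closed invariant set. No invariant measure is assumed, and there is no restriction on the rank or the dimension. If $\dim M$ is less than the minimal dimension $n(G)$ of a non-trivial representation, then $\g$ embeds in the model Lie algebra. It follows that the least dimension of such an action is exactly $n(G)$ for linear connections and exactly $n(G)-1$ for projective structures. When $G$ is split, projective actions in dimension $n(G)-1$ and non-Lorentzian conformal actions in dimension $n(G)-2$ occur only on the model space or its double cover.
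\end{abstract}

\maketitle

\section{Introduction}

By Margulis' superrigidity theorem, the unbounded representations of a lattice $\Gamma$ in a higher-rank simple Lie group $G$ are accounted for by those of $G$. Zimmer's program predicts the same for actions on closed manifolds that preserve a geometric structure. The infinitesimal form of this prediction is that a structure invariant under $\Gamma$ should have $\g$ among its infinitesimal symmetries.

When there is an invariant volume, this comes from cocycle superrigidity \cite{Zi,Gr}. For instance, let $n(G)$ be the minimal dimension of a non-trivial real representation of $\g$. Zimmer proved that an action preserving a connection \emph{and} a volume in dimension less than $n(G)$ preserves a Riemannian metric. For recent work on volume-preserving analytic actions, see \cite{RW}.

Affine, projective and conformal structures do not define a volume, and their basic examples have no invariant measure. For actions of $G$ itself, a general theory was developed by Bader, Frances and Melnick \cite{BFM} and by Nevo and Zimmer \cite{NZ}. It starts from the vector fields of the action, which a lattice does not provide. Pecastaing \cite{Pe1,Pe2} used the invariance principle of \cite{BRW2,BFH1} to bound the \emph{rank} of a cocompact lattice acting conformally. He also classified the projective and the non-Lorentzian conformal actions of maximal rank.

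For general smooth actions, the relevant number is the minimal codimension $v(G)$ of a proper subalgebra of $\g$. The lower bound $\dim M\geq v(G)$ is proved in \cite{BFH1,BFH2,ABZ} for split groups and many others, and the case of equality is studied in \cite{BRW3}. It can be far from $n(G)$: for the split form of $E_8$, we have $v(G)=57$ and $n(G)=248$.

In this article we prove the infinitesimal prediction without any invariant measure.

\subsection{Main results}

Throughout, $G$ is the group of real points of a simply connected, almost simple algebraic group over $\R$, of real rank $r\geq2$, and $\Gamma<G$ is a lattice, \emph{uniform or not}. Lattices of other connected linear simple groups are covered by taking preimages.

Let $(M,B,\omega)$ be a smooth Cartan geometry of type $(\h,P)$ on a closed connected manifold. We assume that it is of \emph{algebraic type}: $P$ has finite index in a real algebraic subgroup of $\Aut(\h)$. This includes linear connections and pseudo-Riemannian, projective, conformal and non-degenerate CR structures. An action $\rho:\Gamma\to\Aut(M,B,\omega)$ is \emph{unbounded} if its image is not relatively compact. Formal Killing fields are recalled in Section \ref{ss:killing}.

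\begin{theorem}\label{thm:killing}
Let $\rho:\Gamma\to\Aut(M,B,\omega)$ be unbounded. Then every non-empty closed $\Gamma$-invariant subset of $M$ contains a point at which the Lie algebra of formal Killing fields has a subalgebra isomorphic to $\g$.
\end{theorem}

For an analytic geometry, formal Killing fields integrate and extend to the universal cover \cite{Gr,Me}. So in this case $\g$ acts faithfully on $\tilde M$ by Killing fields.

\begin{theorem}\label{thm:model}
If $\rho$ is unbounded and $\dim M<n(G)$, then $\h$ contains a subalgebra isomorphic to $\g$.
\end{theorem}

In particular, the volume can be removed from Zimmer's theorem.

\begin{corollary}\label{cor:bounds}
Consider an unbounded action of $\Gamma$ on a closed connected $n$-manifold with one of the following structures.
\begin{enumerate}
\item A linear connection. Then $n\geq n(G)$.
\item A projective class of connections. Then $n\geq n(G)-1$.
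\item A conformal class of signature $(p,q)$, with $3\leq n<n(G)$. Then $\g$ embeds in $\mathfrak{so}(p+1,q+1)$, so that $n\geq n(G)-2$.
\end{enumerate}
The first two bounds are attained for every $\Gamma$.
\end{corollary}

The bounds are Theorem \ref{thm:model} for $\h=\mathfrak{gl}(n,\R)\ltimes\R^n$, $\mathfrak{sl}(n+1,\R)$ and $\mathfrak{so}(p+1,q+1)$. If $V$ is a non-trivial representation of dimension $n(G)$, equality holds for the Hopf manifold $(V\setminus\{0\})/\langle2\,\mathrm{id}\rangle$ and for $\mathbf P(V)$.

In the limit cases we obtain a global conclusion. An irreducible representation is \emph{proximal} if its highest weight space is a line.

\begin{theorem}\label{thm:global}
Assume that the non-trivial representations of $\g$ of dimension $n(G)$ are proximal, as is the case when $\g$ is split or of the form $\mathfrak{so}(k,l)$. Let $M$ be a closed connected $n$-manifold.
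\begin{enumerate}
\item If $n=n(G)-1$ and $\Gamma$ has an unbounded projective action on $M$, then $M$ is projectively equivalent to $\R P^n$ or $\mathbf S^n$.
\item If $n=n(G)-2$ and $\Gamma$ has an unbounded conformal action on $M$ in signature $(p,q)$, with $\min(p,q)\geq2$, then $M$ is conformally equivalent to $\Ein^{p,q}$ or its double cover.
\end{enumerate}
\end{theorem}

For example, a lattice in the split form of $E_8$ has no unbounded projective action below dimension $247$. In that dimension it has one only on $\R P^{247}$ and $\mathbf S^{247}$. Its rank is $8$, so this is far from the maximal rank situation of \cite{Pe2}.

\begin{remark}
Theorem \ref{thm:killing} is an infinitesimal statement. Outside the setting of Theorem \ref{thm:global}, we do not prove that the action extends to $G$ on a cover of $M$. The conformal bound in Corollary \ref{cor:bounds} is not sharp for every $G$.
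\end{remark}

\subsection{Structure of the proof: symmetries of a measure on the suspension}

As in \cite{BRW2}, we choose on the suspension a measure $\mu$ which is invariant under $AN$ and projects to the Haar measure. In general $\mu$ is not $G$-invariant. We show that it is nevertheless invariant along the root directions of another copy of $\g$, which is the graph of a homomorphism from $\g$ to the Killing algebra.

The Cartan connection identifies the leafwise measures of $\mu$ with measures on nilpotent groups of Killing transformations. We then follow the high entropy method of Einsiedler and Katok \cite{EK}: leafwise measures are products, hence invariant under commutators. Measure rigidity was used on boundary actions in a related way in \cite{BRW3,ABZ}.

The proof of the product structure in \cite{EK} uses elements acting isometrically on some leaves. We have no such elements, because the derivative cocycle may drift subexponentially in a non-compact group. The main technical point is a different proof (Proposition \ref{prop:product}). It deduces the product structure from the additivity of entropy, through the equality case of an information inequality for partitions into rectangles.

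\subsection*{Plan of the article}

Section \ref{s:suspension} describes Lyapunov manifolds in terms of Killing fields. Section \ref{s:product} establishes the product structure. Theorems \ref{thm:killing}, \ref{thm:model} and \ref{thm:global} are proved in Sections \ref{s:algebra}, \ref{s:model} and \ref{s:completeness} respectively.

\subsection*{Conventions and notations}

We fix an Iwasawa decomposition of $G$, with solvable part $AN$ and restricted root spaces $\g_\beta$. We write $\lambda(a)$ for $\lambda(\log a)$. In a finite-dimensional $\g$-module, a vector killed by $\fa+\n$ is killed by $\g$, since it is a highest weight vector of weight $0$. After a finite extension of the structure group, we assume that $P$ is the group of real points of an algebraic group. Recall that $\Aut(M,B,\omega)$ acts properly on $B$.

\section{The suspension of the Cartan bundle}\label{s:suspension}

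\subsection{Formal Killing fields}\label{ss:killing}

For $\xi\in\h$, let $\tilde\xi=\omega^{-1}(\xi)$. The curvature $\kappa$ is given by
\[
\omega_b([\tilde\xi,\tilde\eta])=[\xi,\eta]-\kappa_b(\xi,\eta),
\]
and $\kappa_b(\xi,\eta)=0$ as soon as $\xi$ or $\eta$ is in $\p$. Let $\Phi_k$ be the list of the derivatives of $\kappa$ of order at most $k$ along the fields $\tilde\xi$, and let $\Phi=(\Phi_k)_k$. Each $\Phi_k$ takes values in a sum of tensor products of $\h$ and $\h^*$. It is $P$-equivariant and invariant under automorphisms. The space of \emph{formal Killing fields} at $b$ is
\[
\fk(b)=\{\xi\in\h:\ (\tilde\xi\,\Phi_k)(b)=0\text{ for all }k\}.
\]
Every iterated derivative of $\Phi_k$ is a contraction of some $\Phi_l$, so its derivative at $b$ along $\fk(b)$ vanishes too. It follows that $\fk(b)$ is a Lie algebra for the bracket $[\xi,\eta]-\kappa_b(\xi,\eta)$. It depends only on $\Phi(b)$.

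\subsection{The suspension}

Let $Y=\Gamma\backslash(G\times B)$, on which $G\times P$ acts on the right, and let
\[
\pi:Y\to Z=Y/P=\Gamma\backslash(G\times M),\qquad \pi_0:Z\to\Gamma\backslash G
\]
be the projections. The map $\Phi$ descends to $Y$. The Maurer--Cartan form and $\omega$ define a parallelism of $Y$ with values in $\g\oplus\h$. We write $ye^\xi$ for the time-one flow of the constant field $\xi\in\g\oplus\h$, when it is defined. For $h\in G\times P$,
\begin{equation}\label{eq:equiv}
(ye^\xi)h=(yh)\,e^{\Ad(h^{-1})\xi}.
\end{equation}

Fix a compact set $B_0$ with $B_0P=B$, and put $\|h\|=\max\|\Ad(h^{\pm1})\|$. The \emph{size} of $y\in Y$ is
\[
|y|=\inf\{\|g\|\,\|p\|:\ y=\Gamma(g,b_0p),\ b_0\in B_0\}.
\]
We use the following estimates, in which ``polynomial'' refers to $|y|$.
\begin{itemize}
\item[(S1)] The map $\xi\mapsto ye^\xi$ is a chart on a ball of inverse polynomial radius. On this ball the size, the distortion and each derivative of each $\Phi_k$ are polynomially bounded. The same holds for $(\xi,\eta)\mapsto ye^\xi e^\eta$ on a pair of complementary subspaces, and for $\xi\mapsto\pi(ye^\xi)$ on a complement of $\p$.
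\item[(S2)] For $p\in P$, $\|p\|$ is bounded by a polynomial in $|y|\,|yp|$.
\end{itemize}
They follow from \eqref{eq:equiv} and the compactness of $B_0$. In the non-uniform case, one also uses that the word length of $\gamma\in\Gamma$ is comparable to $\log\|\gamma\|$ \cite{LMR}. As in \cite{BRW2,BFH2}, this implies that the $P$-valued cocycle defined by $Y$ and $B_0$ is log-integrable for every measure projecting to the Haar measure of $\Gamma\backslash G$.

\subsection{Reduction of the structure group}

Let $K\subset M$ be non-empty, closed and $\Gamma$-invariant. The probability measures on $\Gamma\backslash(G\times K)$ that project to the Haar measure form a compact convex set. Since $AN$ is amenable and ergodic on $\Gamma\backslash G$, this set contains an $AN$-invariant ergodic measure $\mu$, \emph{which we fix from now on}. By the Mautner phenomenon, $\mu$ is $A$-ergodic.

\begin{lemma}\label{lem:reduction}
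There exist a value $\Phi^0$ of $\Phi$, with algebraic stabilizer $S<P$, a diagonalizable homomorphism $\chi:A\to S$, with centralizer $C$ in $S$, and a measurable set $Y_1\subset Y_0:=\{\Phi=\Phi^0\}$ with the following properties. The set $Y_1$ is a principal $C$-bundle over a conull subset of $Z$. It is invariant under $a':=(a,\chi(a))$ for all $a\in A$, and for $y\in Y_1$,
\begin{equation}\label{eq:tempered}
\log|ya'|=o(\|\log a\|).
\end{equation}
\end{lemma}

\begin{proof}
Orbits of algebraic actions are locally closed. By ergodicity, each $\Phi_k$ thus takes its values in a single $P$-orbit over a conull set. The stabilizers form a decreasing sequence of algebraic groups, which is eventually constant. This gives $\Phi^0$ and $S$.

Apply Oseledets' theorem to the action of $A$ on $Y\times_P\h$. In the frame $y\in Y_0$, let $\chi_y(a)$ act by $e^{-\lambda(a)}$ on the Oseledets space of exponent $\lambda$. By Chevalley's theorem, $S$ is the stabilizer of a line in a tensor representation. This line defines an invariant line bundle, which lies in a single Oseledets space, so $\chi_y(A)\subset S$. By ergodicity, the $S$-conjugacy class of $\chi_y$ is almost surely that of a fixed $\chi$. Put $Y_1=\{y\in Y_0:\chi_y=\chi\}$. Then \eqref{eq:tempered} follows from Lyapunov regularity and from the sublinearity of cusp excursions.
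\end{proof}

Let $A'=\{a':a\in A\}$, with Lie algebra $\fa'$. Let $\fk$ be the Killing algebra on $Y_0$. Then $\s=\fk\cap\p$ is the Lie algebra of $S$. The Lie algebras $\g\oplus\h$ and $\g\oplus\fk$ are graded by the weights $\lambda\in\fa^*$ of $\Ad(A')$. By \eqref{eq:equiv} and \eqref{eq:tempered}, the weight spaces are the Oseledets spaces, the weight $\lambda$ having exponent $-\lambda$.

\subsection{Lyapunov manifolds as Killing orbits}

Call \emph{admissible} the set $\Lambda$ of non-zero weights lying in a given closed convex cone containing no line. It is a \emph{ray} if the cone is a half-line. Let $\fu_\Lambda=\bigoplus_{\lambda\in\Lambda}(\g\oplus\fk)_\lambda$, and let $U_\Lambda$ be the corresponding simply connected nilpotent group. We write $G_\Lambda$ for its factor in $G$.

Restrict the maps $\xi\mapsto\pi(ya'e^\xi)$ to a graded complement of $\p$. They are Lyapunov charts along the orbit of $z=\pi(y)$, in which $A$ acts \emph{linearly}. In these charts, the Lyapunov manifold $W^\Lambda(z)$ is therefore locally the sum of the weight spaces with weight in $\Lambda$. The global manifold is the union of the preimages of these local pieces under the powers of any $a\in A$ on which $\Lambda$ is positive.

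\begin{lemma}\label{lem:orbits}
Let $y\in Y_1$ and $z=\pi(y)$.
\begin{enumerate}
\item The constant fields of $\fu_\Lambda$ integrate to a right action of $U_\Lambda$ on a set $yU_\Lambda\subset Y_0$, which projects into $W^\Lambda(z)$. If $yu=yu'c$ with $u,u'\in U_\Lambda$ and $c\in C$, then $u=u'$ and $c=e$.
\item Every $z'\in W^\Lambda(z)\cap\pi(Y_1)$ equals $\pi(yu)$ for a unique $u\in U_\Lambda$ with $yu\in Y_1$. If $z'=zg$ with $g\in G_\Lambda$, then $u\in\{g\}\times S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $a$ on which $\Lambda$ is positive. For $\xi\in\fu_\Lambda$, put $y_n=ya'^n$ and $\xi_n=\Ad(a'^{-n})\xi=O(e^{-\delta n})$. By (S1) and \eqref{eq:tempered}, $y_ne^{\xi_n}$ is defined for large $n$, and hence so is $ye^\xi$. All derivatives of $t\mapsto\Phi_k(y_ne^{t\xi_n})$ vanish at $0$. Thus
\[
\Phi_k(y_ne^{\xi_n})-\Phi^0_k=O(e^{-Nn})\quad\text{for every }N.
\]
Applying $\chi(a)^n$, whose norm is at most exponential, we get $\Phi_k(ye^\xi)=\Phi_k^0$.

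The point $ye^\xi$ again has subexponential size along $(a'^n)$, so the argument can be repeated. The orbit of $y$ under these flows is therefore contained in $Y_0$. It is an immersed submanifold \cite{Su}, on which the fields are complete and satisfy the bracket relations of $\fu_\Lambda$. By Palais' theorem they define an action of $U_\Lambda$.

If $yu=yu'c$, apply $a'^n$, which commutes with $c$. Both $yua'^n$ and $yu'a'^n$ are exponentially close to $y_n$. This forces $c=e$, and then $u=u'$ by (S1).

(2) Uniqueness follows from (1). Replacing $y$ by some $y_n$, we may write $z'=\pi(ye^\xi)$, where $\xi\in\g\oplus\h$ has weights in $\Lambda$. Choose $p\in P$ with $y'=ye^\xi p\in Y_1$. For every $a$ on which $\Lambda$ is positive, both $y'a'^n$ and $ye^\xi a'^n$ have subexponential size. By (S2), $\chi(a)^{-n}p\chi(a)^n$ is subexponential, so the non-zero matrix entries of $p$ have weights in $\Lambda\cup\{0\}$. Hence $p=p_+p_0$, where $p_0\in P$ commutes with $\chi(A)$, and $\log p_+\in\p$ has weights in $\Lambda$.

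Let $y''=ye^\xi p_+=y'p_0^{-1}$. The point $y''a'^n$ is exponentially close to $y_n$, while $\Phi(y''a'^n)=p_0\Phi^0$ for all $n$. So $p_0\in C$ and $y''\in Y_1$. If $z'=zg$, we may take $\xi=\log g$. Then $p\in S$, and $u=(g,p_+)$ is the required element.

In general, let $\fm$ be a graded complement of $\fk$ in $\h$. Take a closed cone in $A$ on which the elements of $\Lambda$, and no other weights, are positive. For large $a$ in this cone, we can write uniquely
\[
y''a'=ya'e^{\zeta(a)}e^{\eta(a)},
\]
with $\zeta(a)\in\g\oplus\fk$ and $\eta(a)\in\fm$ exponentially small. By \eqref{eq:equiv} and uniqueness, $(\zeta(a),\eta(a))=\Ad(a'^{-1})(\zeta,\eta)$ for a fixed pair. The weights of this pair must lie in $\Lambda$. By (1), $ya'e^{\zeta(a)}\in Y_0$. For large $k$, the differential of $\Phi_k$ on $Y_0$ is a fixed linear map which is injective on $\fm$. Since $y''a'\in Y_0$, Taylor's formula and (S1) give $\eta=0$.
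\end{proof}

\section{Product structure of leafwise measures}\label{s:product}

\subsection{Leafwise measures and entropy}

By Lemma \ref{lem:orbits}, the leafwise measure of $\mu$ on $W^\Lambda(z)$ lifts to a Radon measure $m_y^\Lambda$ on $U_\Lambda$, defined up to a scalar. It is carried by $\{u:yu\in Y_1\}$, a set on which $u\mapsto\pi(yu)$ is injective. After discarding a null set, the usual properties hold:
\begin{itemize}
\item $e\in\Supp m_y^\Lambda$;
\item $m^\Lambda_{yu}\propto u^{-1}m^\Lambda_y$ if $yu\in Y_1$, and $m^\Lambda_{yh}\propto h^{-1}m^\Lambda_yh$ if $h\in A'C$;
\item for $\Lambda'\subset\Lambda$, the conditional measures of $m_y^\Lambda$ on the cosets $uU_{\Lambda'}$ are almost surely given by the $m_{yu}^{\Lambda'}$.
\end{itemize}

Fix $a$ on which $\Lambda$ is positive, and let $f$ be the action of $a^{-1}$, which expands the leaves $W^\Lambda$. Let $\mathcal P$ be an increasing partition subordinate to $W^\Lambda$, so that $f^{-1}\mathcal P$ refines $\mathcal P$. The entropy along $W^\Lambda$ is $h(\Lambda)=H(f^{-1}\mathcal P\mid\mathcal P)<\infty$. We use two theorems of Brown, Rodriguez Hertz and Wang \cite[Theorems 13.1 and 13.6]{BRW1}. For the suspension, including the non-uniform case, see \cite[\S3]{BRW2}.
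\begin{itemize}
\item[(E1)] $h(\Lambda)$ is the sum of the $h(\Delta)$ over the rays $\Delta\subset\Lambda$.
\item[(E2)] For a ray $\Delta$, we have $h(\Delta)=h_F(\Delta)+\sum_{\beta\in\Delta}\beta(a)\dim\g_\beta$. Here $h_F(\Delta)$ is the entropy along the intersections of $W^\Delta$ with the fibers of $\pi_0$.
\end{itemize}

We also need a standard remark. Let $F=f^\tau$ be the first return map of a power of $f$ to a set $D'$. Let $\mathcal Q$ be an $F$-increasing measurable partition of $D'$, whose atoms are subsets of leaves with positive finite leafwise measure. Then
\begin{equation}\label{eq:induced}
H(F^{-1}\mathcal Q\mid\mathcal Q)=h(\Lambda)\int_{D'}\tau\,d\mu,
\end{equation}
where the left side is computed with $\mu|_{D'}$. Indeed, the information functions of $\mathcal Q$ and $\mathcal P$ for $F$ are non-negative. They differ by the coboundary of the logarithm of the ratio of the leafwise measures of the two atoms, so they have the same Birkhoff averages. The same argument shows that the Birkhoff average of the information function of $\mathcal P$ for $f$ is $A$-invariant. It is thus almost surely equal to $h(\Lambda)$.

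\subsection{Partitions into rectangles}

The following inequality is known in information theory, see \cite{KRV}. We need its equality case.

\begin{lemma}\label{lem:rectangles}
Let $m$ be a probability measure on a product $X_1\times X_2$ of standard Borel spaces, with marginals $m_1,m_2$. Let $\mathcal R$ be a countable family of pairwise disjoint rectangles, with conull union and finite entropy. Then
\[
H(\mathcal R)\geq H(\mathcal R\mid x_1)+H(\mathcal R\mid x_2).
\]
In case of equality, $m(R)=(m_1\times m_2)(R)$ for all $R\in\mathcal R$.
\end{lemma}

\begin{proof}
Let $\nu$ be the probability measure obtained by replacing each $m|_R$ with the product measure on $R$ that has the same marginals. With respect to $m_1\times m_2$, its density on $R$ is
\[
\varphi=\frac{m(R\mid x_1)\,m(R\mid x_2)}{m(R)}.
\]
Since $\nu|_R$ and $m|_R$ have the same marginals,
\[
\int\log\varphi\,d\nu=H(\mathcal R)-H(\mathcal R\mid x_1)-H(\mathcal R\mid x_2).
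\]
The left side is a relative entropy. It is non-negative, and it vanishes only if $\nu=m_1\times m_2$.
\end{proof}

\subsection{The product formula}

\begin{proposition}\label{prop:product}
Let $\Lambda$ be an admissible set contained in a plane, $\Delta$ an extremal ray of $\Lambda$, and $\Lambda'=\Lambda\setminus\Delta$. For almost every $y$, the measure $m_y^\Lambda$ is proportional to the image of $m_y^{\Lambda'}\times m_y^\Delta$ under $(u',u)\mapsto u'u$.
\end{proposition}

\begin{proof}
The group $U_{\Lambda'}$ is normal in $U_\Lambda$. So, in the coordinates $(u',u)$, the left cosets of $U_\Delta$ and of $U_{\Lambda'}$ are the two families of coordinate slices. Left translations and conjugations by $A'C$ send rectangles to rectangles.

We view each leaf as the set $yU_\Lambda$, identifying points that differ by $C$. It contains the typical points of $W^\Lambda(z)$, and $f$ permutes these leaves. Inclusions and intersections below are those of subsets of these leaves, not only modulo null sets.

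\smallskip\noindent\textbf{Step 1: a flow box.}
Let $\mathcal B_t=\{u'u:\|\log u'\|<t,\ \|\log u\|<t\}$, and fix a small $\varepsilon>0$. After replacing $\mathcal P$ by $f^k\mathcal P$, there is a constant $c$ and a set of positive measure of points $z$ that have a lift $y\in Y_1$ with
\[
\pi(y\mathcal B_3)\subset\mathcal P(z),\qquad |yua'^n|\leq ce^{\varepsilon n}\quad(u\in\mathcal B_3,\ n\geq0).
\]
Select measurably one such $y$ in each atom of a family of positive measure. The sets $y\mathcal B_3$ are pairwise disjoint. For $t\in(1,2)$ to be chosen, we call \emph{plaques} the sets $y\mathcal B_t$. Their union $D$ has positive measure.

Suppose that $Q,Q'$ are plaques and that $f^{-n}Q$ meets $Q'$. By (S2), the frames of $f^{-n}Q$ and $Q'$ differ by an element of $C$ of norm $e^{O(\varepsilon n)}$. If $\varepsilon$ is small enough, $f^{-n}Q$ thus has diameter at most $c'e^{-\delta n}$ in the coordinates of $Q'$, for some fixed $c',\delta>0$.

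\smallskip\noindent\textbf{Step 2: a Markov structure with rectangular atoms.}
Let $N_n$ be the set of points of the boxes $y\mathcal B_3$ at which $\|\log u'\|$ or $\|\log u\|$ is within $c'e^{-\delta n}$ of $t$. As in \cite{LS}, Fubini's theorem gives a value of $t$ for which $\sum\mu(N_n)<\infty$. Choose a large $n_0$ with $\sum_{n\geq n_0}\mu(N_n)<\mu(D)$.

Call a plaque $Q$ \emph{good} if, for every positive multiple $n$ of $n_0$, the set $f^{-n}Q$ is contained in a plaque or is disjoint from $D$. If this fails for some $n$, then $f^{-n}Q\subset N_n$. Hence the union $D'$ of the good plaques has positive measure.

Let $\mathcal Q$ be the partition of $D'$ into plaques, and $F$ the first return map of $f^{n_0}$ to $D'$. By goodness, the atoms of $F^{-k}\mathcal Q$ are sets of the form $f^{-n}Q$, and each is contained in an atom of $\mathcal Q$. They are pairwise disjoint rectangles, and their diameters tend to $0$ uniformly as $k\to\infty$.

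\smallskip\noindent\textbf{Step 3: equality of entropies.}
Apply \eqref{eq:induced} to $\mathcal Q$ and to its traces on the leaves of $\Lambda'$ and of $\Delta$. By (E1), $h(\Lambda)=h(\Lambda')+h(\Delta)$. Therefore, in almost every good plaque and for every $k$, the family $F^{-k}\mathcal Q$ achieves equality in Lemma \ref{lem:rectangles}. Letting $k\to\infty$, we see that the leafwise measure is a product on almost every good plaque.

By Poincar\'e recurrence, for almost every $z\in D'$ the forward images of good plaques that contain $z$ exhaust its leaf. So the whole leafwise measure is a product. This property is $A$-invariant, hence it holds almost everywhere. The two factors are the conditional measures on the coordinate slices.
\end{proof}

\subsection{Invariance under commutators}

Let $I^\Lambda(y)=\{u\in U_\Lambda:m_y^\Lambda u=m_y^\Lambda\}$, with Lie algebra $\fii^\Lambda(y)$. For a ray $\Delta$, let $\fv^\Delta(y)$ be the smallest subalgebra of $\fu_\Delta$ containing $\log\Supp m_y^\Delta$. It contains $\fii^\Delta(y)$.

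These subalgebras define measurable $A$-invariant subbundles. So they are almost surely sums of their intersections with the Oseledets spaces, that is, they are graded. We write $\fii_\lambda\subset\fv_\lambda$ for the components of weight $\lambda\in\Delta$ of $\fii^\Delta(y)\subset\fv^\Delta(y)$.

The closed group $I^\Lambda(y)$ is almost surely connected. Otherwise, the distance from $e$ to the other components, read in a measurable frame, would be a positive function tending to $0$ along the returns of $a^n$ to a set where the frame has bounded size. This contradicts recurrence.

\begin{proposition}\label{prop:commutators}
For almost every $y$, and for linearly independent weights $\lambda,\nu$, we have $[\fv_\lambda,\fv_\nu]\subset\fii_{\lambda+\nu}$.
\end{proposition}

\begin{proof}
Let $\Delta_1,\Delta_2$ be the rays of $\lambda,\nu$, and $\Lambda$ the set of weights strictly between them. Write $m,m_1,m_2$ for the leafwise measures of $\Lambda,\Delta_1,\Delta_2$ at $y$. By Proposition \ref{prop:product}, the leafwise measure of $\Lambda\cup\Delta_1\cup\Delta_2$ is proportional to the image of $m\times m_1\times m_2$ under each of the maps $uu_1u_2$ and $uu_2u_1$.

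Disintegrating over the quotient by $U_\Lambda$, we get a constant $c$ such that $m\,u_1u_2=c\,m\,u_2u_1$ for almost every $(u_1,u_2)$. By continuity this holds on $\Supp m_1\times\Supp m_2$, and $u_1=u_2=e$ gives $c=1$. Hence $u_1u_2u_1^{-1}u_2^{-1}\in I^\Lambda(y)$.

For $m_1$-almost every $u_1$, the product formula also gives $m^\Lambda_{yu_1}\propto u_1^{-1}mu_1$. So $\fii^\Lambda(y)$ and $\Ad(u_1^{-1})\fii^\Lambda(y)$ are both graded. Conjugating by elements of $A'$ that contract $u_1$ to $e$, we see that they are equal. Thus both supports normalize $I^\Lambda(y)$, and they commute modulo this connected group. Taking Zariski closures, we obtain
\[
[\fv^{\Delta_1},\fv^{\Delta_2}]\subset\fii^\Lambda(y).
\]

Finally, let $\Delta$ be the ray of $\lambda+\nu$. The group $I^\Lambda(y)\cap U_\Delta$ preserves almost every conditional measure of $m$ on the cosets of $U_\Delta$. Since $I^\Lambda$ is constant along $U_\Lambda$-orbits, it follows that $I^\Lambda(y)\cap U_\Delta\subset I^\Delta(y)$ almost surely.
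\end{proof}

\section{A copy of $\g$ in the Killing algebra}\label{s:algebra}

Let $\pr:\g\oplus\fk\to\g$ be the first projection. A root $\beta$ is \emph{indivisible} if $\beta/2$ is not a root.

\subsection{Projections of the supports}

\begin{lemma}\label{lem:supports}
For almost every $y$ and every indivisible root $\beta$, we have $\pr(\fv_\beta)=\g_\beta$. If $\beta>0$, then $\pr(\fv_\beta\cap(\g\oplus\s))=\g_\beta$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the ray of $\beta$. The subspace $\fw=\pr(\fv_\beta)$ is invariant under $A$ and $C$ as a function of $y$, hence almost surely constant. The measure $m_y^\Delta$ projects into the group $L=\exp(\fw\oplus\g_{2\beta})$.

Let $\mathcal P_0$ be the pull-back by $\pi_0$ of an increasing partition of $\Gamma\backslash G$ subordinate to $L$-orbits. Its entropy $h_0$ is the logarithmic Jacobian of $f$ along $L$. Let $\mathcal P$ be increasing and subordinate to $W^\Delta$. The atoms of $\mathcal Q=\mathcal P\vee\mathcal P_0$ have positive leafwise measure. By \eqref{eq:induced} and the chain rule,
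\[
n\,h(\Delta)=H(f^{-n}\mathcal Q\mid\mathcal Q)\leq nh_0+\sum_{k=1}^nH(f^{-1}\mathcal Q\mid\mathcal Q\vee f^{-k}\mathcal P_0).
\]
The terms of the sum converge to $h_F(\Delta)$, so $h(\Delta)\leq h_0+h_F(\Delta)$. By (E2), $\fw=\g_\beta$.

If $\beta>0$, then $\mu$ is $G_\Delta$-invariant. So, for almost every $z$, the point $zg$ is typical for Haar-almost every $g\in G_\Delta$. By Lemma \ref{lem:orbits}(2), it equals $\pi(yu)$ with $u\in\{g\}\times S$ and $yu\in Y_1$. As $e\in\Supp m^\Delta_{yu}$, we have $u\in\Supp m_y^\Delta$. The components of weight $\beta$ of these elements $\log u$ give the second claim.
\end{proof}

\subsection{An ideal made of symmetries}

Fix a typical $y$. Let $\fe\subset\g\oplus\fk$ be the subalgebra generated by $\fa'$ and the $\fv_\lambda$. Let $\fj$ be the sum of the $[\fv_\lambda,\fv_\nu]$ over all linearly independent pairs, and put
\[
\fz=\sum_\lambda[\fv_{-\lambda},\fj_\lambda],\qquad\fl=\fj\oplus\fz.
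\]
By Proposition \ref{prop:commutators}, $\fj_\lambda\subset\fii_\lambda\subset\fv_\lambda$ for all $\lambda$.

\begin{lemma}\label{lem:ideal}
The subspace $\fl$ is an ideal of $\fe$, and $\pr(\fl)=\g$.
\end{lemma}

\begin{proof}
Let $j=[x_1,x_2]\in\fj_\lambda$, where $x_i\in\fv_{\lambda_i}$ and $\lambda_1,\lambda_2$ are independent. Let $v\in\fv_\nu$. If $\nu$ is independent of $\lambda$, then $[v,j]\in\fj$. If $\nu=c\lambda$, write
\begin{equation}\label{eq:jacobi}
[v,j]=[[v,x_1],x_2]+[x_1,[v,x_2]].
\end{equation}
The inner brackets are in $\fj$. If $c\neq-1$, the outer brackets involve independent weights, so $[v,j]\in\fj$. If $c=-1$, then $[v,j]\in\fz$.

Next, the Jacobi identity shows that $[[\fv_\theta,\fv_{-\theta}],\fv_\nu]\subset\fj$ whenever $\theta$ and $\nu$ are independent. A generator $[v,j]$ of $\fz$ lies in $[\fv_\lambda,\fv_{-\lambda}]$. By \eqref{eq:jacobi}, it also lies in $[\fv_{\lambda_1},\fv_{-\lambda_1}]+[\fv_{\lambda_2},\fv_{-\lambda_2}]$. Any weight $\nu\neq0$ is independent of $\lambda$, or of both $\lambda_1$ and $\lambda_2$. Hence $[\fz,\fv_\nu]\subset\fj$, and $\fl$ is an ideal.

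By Lemma \ref{lem:supports}, $\pr(\fe)=\g$. As $r\geq2$, there are two adjacent simple roots, and the bracket of their root spaces is non-zero. So $\pr(\fl)$ is a non-zero ideal of $\g$.
\end{proof}

Choose an $A'$-invariant Levi subalgebra of $\fl$ \cite{Mo}. One of its simple ideals projects isomorphically onto $\g$. This ideal is a graph
\[
\g'=\{(X,\psi X):X\in\g\},
\]
where $\psi:\g\to\fk$ is a Lie algebra homomorphism. Consider also the subalgebra
\[
\q=\pr(\fl\cap(\g\oplus\s))\subset\g.
\]

\begin{lemma}\label{lem:dichotomy}
Either $\mu$ is $G$-invariant, or for almost every $y$ we have $\q\neq\g$, and $\psi$ is injective.
\end{lemma}

\begin{proof}
The condition $\q=\g$ is invariant under $A'$ and $C$, so it holds almost everywhere or almost nowhere. Suppose that it holds. For every root vector $X\in\g_\beta$, there is then $s\in\s$ with $(X,s)\in\fii_\beta$. The flow of $(X,s)$ projects on $Z$ to the flow of $X$. The latter thus preserves the leafwise measures of the ray of $\beta$, hence preserves $\mu$. So $\mu$ is $G$-invariant. Finally, $\psi=0$ would imply $\q=\g$.
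\end{proof}

\subsection{Conclusion}

\begin{lemma}\label{lem:invariant}
If $\mu$ is $G$-invariant, then $\s$ contains a copy of $\g$.
\end{lemma}

\begin{proof}
We use Zimmer's cocycle superrigidity, in the form proved in \cite{FM}. The log-integrable cocycle $G\times Z\to P$ is cohomologous to the product of a homomorphism $\varpi:G\to P$ and a cocycle with values in a compact group centralizing $\varpi(G)$.

If $\varpi$ were trivial, there would be a finite $G$-invariant measure on $Y$, hence a finite $\Gamma$-invariant measure on $B$. As $\Aut(M,B,\omega)$ acts properly on $B$, the action would be bounded. So $\varpi$ is non-trivial.

Read in the corresponding measurable frame, $\Phi_k$ is an equivariant map to a linear representation. By Poincar\'e recurrence, its values are almost surely fixed by the image of any given split one-parameter subgroup of $G$. Finitely many such subgroups generate $G$. So $\varpi(G)$ is conjugate into $S$.
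\end{proof}

In both cases of Lemma \ref{lem:dichotomy}, $\fk$ contains a copy of $\g$. Since $\mu$ is supported on the suspension of $K$, this proves Theorem \ref{thm:killing}.

\section{Embedding in the model algebra}\label{s:model}

In this section we assume $\dim M<n(G)$. If $\mu$ is $G$-invariant, Theorem \ref{thm:model} follows from Lemma \ref{lem:invariant}, because $\s$ is a subalgebra of $\h$. So we assume that $\mu$ is not $G$-invariant. The difficulty is that $\psi$ is a homomorphism for the bracket of $\fk$, which differs from that of $\h$ by the curvature.

Let $\ft_+$ be the subalgebra generated by the spaces $\fv_\beta\cap(\g\oplus\s)$, for positive indivisible roots $\beta$, and let $\ft=\fa'+\ft_+$. By Lemma \ref{lem:supports},
\[
\ft\subset\fe\cap(\g\oplus\s),\qquad\pr(\ft)=\fa+\n.
\]

\subsection{Equivariance of $\psi$}

\begin{lemma}\label{lem:centralize}
The subalgebra $\g'$ centralizes $\fl_0:=\f l\cap(0\oplus\fk)$.
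\end{lemma}

\begin{proof}
Let $\fl_{00}=\fl\cap(0\oplus\s)$. Each $m_y^\Delta$ is carried by a set on which $u\mapsto\pi(yu)$ is injective. It cannot be invariant under a non-trivial element of $S$. So $\fl_{00}$ has only the weight $0$, and therefore $[\ft_+,\fl_{00}]=0$. The natural map $\fl\to\h/\p$ has kernel $\fl\cap(\g\oplus\s)$, whence
\begin{equation}\label{eq:count}
\dim M\geq\dim(\fl_0/\fl_{00})+\codim\q\geq\dim(\fl_0/\fl_{00})+v(G).
\end{equation}

Suppose that $\g'$ acts non-trivially on $\fl_0$. It then acts non-trivially on some composition factor $E=E_1/E_2$ of the $\fe$-module $\fl_0$. The image of $\fe$ in $\End(E)$ is reductive. The image of $\g'$ is a simple ideal of the image of the ideal $\fl$, so it is a direct factor of the image of $\fe$. Consequently, $E$ is a sum of copies of a non-trivial irreducible $\g$-module $V$. An element of $\fe$ projecting to $X$ acts on $E$ as $X+c$, where $c$ commutes with $\g$.

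Let $w\neq0$ be in the image of $\fl_{00}\cap E_1$ in $E$. It is killed by $\ft_+$. Decompose $w$ into weight vectors for $\fa\subset\g$, and take a non-zero component of maximal weight. The operators $c$ preserve these weights, so this component is killed by $\n$. Thus the image of $\fl_{00}\cap E_1$ projects injectively to the highest weight space of $E$. If $d$ is the dimension of the highest weight space of $V$, then \eqref{eq:count} gives
\[
\dim M\geq\dim V-d+v(G).
\]

If $d\leq v(G)$, then $\dim M\geq\dim V\geq n(G)$. If $d>v(G)$, note that the Weyl orbit of the highest weight has at least $r+1$ elements. So $\dim V-d\geq rd$, and $\dim M\geq(r+1)v(G)$. Now
\[
n(G)\leq(r+1)\,v(G),
\]
as one reads from the tables in \cite{BFH2}. Indeed, $n(G)\leq3v(G)$ except for $E_{7(-5)}$ and the forms of $E_8$, for which $n(G)\leq5v(G)$ and $r\geq4$. In both cases we contradict $\dim M<n(G)$.
\end{proof}

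Thus $\g'$ is the derived algebra of the centralizer of $\fl_0$ in $\fl$, and it is normalized by $\fe$. Brackets with elements of $\s$ are the same in $\fk$ and in $\h$. So we have, \emph{in the Lie algebra $\h$},
\begin{equation}\label{eq:psi}
[s,\psi X']=\psi[X,X']\qquad\text{for all }(X,s)\in\ft,\ X'\in\g.
\end{equation}

Since $\dim M<n(G)\leq\dim\g$, the subspace $\psi^{-1}(\s)$ is non-zero. It is $(\fa+\n)$-invariant by \eqref{eq:psi}, so it contains a root vector $X\neq0$. Choose $H\in\fa$ with $[H,X]=2X$. As $\psi X\in\s$, the relation $[\psi H,\psi X]=2\psi X$ holds in $\h$. Hence
\begin{equation}\label{eq:nonnil}
\ad_\h(\psi H)\text{ is not nilpotent.}
\end{equation}

\subsection{Removing the curvature}

\begin{lemma}\label{lem:traces}
Let $W$ be a finite-dimensional representation of $\h$ in which $\psi H$ is not nilpotent. Let $\mathcal A$ be the quotient by its radical of the unital associative subalgebra of $\End(W)$ generated by $\psi(\g)$. Let $\fr\subset\mathcal A$ be the Lie algebra generated by the image of $\psi(\g)$. Then there is a non-zero homomorphism $\varpi:\g\to\fr$ such that, in $\mathcal A$,
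\[
[\varpi X,\psi X']=\psi[X,X']\qquad(X,X'\in\g).
\]
\end{lemma}

\begin{proof}
Extend $\psi$ to a homomorphism $\varphi$ from the tensor algebra $T$ of $\g$ to $\End(W)$. By \eqref{eq:psi}, the linear form $\Tr\circ\varphi$ is killed by $\fa+\n$ in each degree. It is therefore $G$-invariant. The kernel of $T\to\mathcal A$ is
\[
\{t\in T:\ \Tr\varphi(tt')=0\text{ for all }t'\in T\},
\]
so it is $G$-invariant too. Thus $G$ acts on $\mathcal A$ by automorphisms, and the map $\g\to\mathcal A$ is equivariant. This map is non-zero, because $\psi H$ is not nilpotent.

The Lie algebra $\fr$ generates the semisimple algebra $\mathcal A$. So it is reductive, and its center lies in the center of $\mathcal A$. The latter has a finite automorphism group, hence is fixed by $G$. It follows that $\g$ acts on $\fr$ through inner derivations of $[\fr,\fr]$, and this defines $\varpi$.
\end{proof}

\subsection{Conclusion}

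By \eqref{eq:nonnil}, Lemma \ref{lem:traces} applies to the adjoint representation of $\h$. The algebra $\fr$ contains a copy of $\g$, and it is a quotient of a subalgebra of $\h$. By Levi's theorem this copy lifts to $\h$, which proves Theorem \ref{thm:model}.

\section{Completeness in the minimal dimension}\label{s:completeness}

We now prove Theorem \ref{thm:global}, using the normal Cartan geometry of the structure. Here $\h=\mathfrak{sl}(n+1,\R)$ or $\mathfrak{so}(p+1,q+1)$. Its standard representation $W$ has dimension $n(G)$, and $\p$ is the stabilizer of a line $\ell\subset W$. We rely on the following result.

\begin{theorem*}[{\cite[Theorem 3]{Pe2}}]
Let $M$ be a closed connected manifold locally modeled on $\R P^n$, $n\geq2$, or on $\Ein^{p,q}$, $\min(p,q)\geq2$. If every point has a neighborhood which is projectively equivalent to $\R^n$, respectively conformally equivalent to $\R^{p,q}$, then $M$ is equivalent to the model or to its double cover.
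\end{theorem*}

Let $K$ be any orbit closure, and let $\mu$ be as before. A simple subalgebra of $\p$ acts faithfully on $\h/\p$, whose dimension is less than $n(G)$. By Lemma \ref{lem:invariant}, $\mu$ is thus not $G$-invariant, and Section \ref{s:model} applies.

\subsection{The isotropy}

Apply Lemma \ref{lem:traces} to $W$. Some irreducible $\mathcal A$-module, which is a subquotient of $W$, carries a non-trivial action of $\g$. Its dimension is at least $n(G)=\dim W$. So $\psi(\g)$ acts irreducibly on $W$, the radical is zero, and $\varpi:\g\to\h$ is an irreducible representation on $W$.

For $(X,s)\in\ft$, the element $s-\varpi X$ commutes with $\psi(\g)$, by \eqref{eq:psi}. It therefore commutes with $\varpi(\g)\subset\mathcal A$. By proximality it is a scalar, and since it is traceless it vanishes. Thus
\[
\varpi(\fa+\n)\subset\s,\qquad d\chi=\varpi|_\fa.
\]
In particular, $\ell$ is the highest weight line. All the weights of $\h/\p\subset\Hom(\ell,W/\ell)$ are then strictly negative on the positive Weyl chamber.

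\subsection{Vanishing of the curvature}

Each derivative of $\kappa$, evaluated on $Y_0$, is a tensor on $\h$ killed by $\varpi(\fa+\n)$, hence by $\varpi(\g)$. Consider the vectors of $\h$ on which its last curvature argument vanishes. They form a $\varpi(\g)$-submodule containing $\p$. The quotient is a $\g$-module whose weights are all strictly negative on a chamber, so it is zero. Hence $\Phi^0=0$ and $\fk=\h$.

\subsection{Conclusion}

Let $\n_-\subset\h$ be the nilradical of the stabilizer of the $\chi(A)$-invariant hyperplane complementary to $\ell$. It is a graded abelian complement of $\p$, and it lies in $\fu_\Lambda$ for some admissible set $\Lambda$. Let $y=\Gamma(g,b)\in Y_1$, with $b$ over a point $x\in K$.

By Lemma \ref{lem:orbits}(1), the map $\xi\mapsto be^\xi$ is defined on all of $\n_-$, and it pulls $\omega$ back to $d\xi$. Its projection to $M$ is therefore a projective immersion of $\R^n$, or a conformal immersion of $\R^{p,q}$. This immersion is injective. Indeed, suppose that $\pi(ye^\xi)=\pi(ye^{\xi'})$. Applying a large power of an element that contracts $\n_-$ brings both vectors into a Lyapunov chart, so $\xi=\xi'$.

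Hence $x$ has a neighborhood equivalent to $\R^n$ or $\R^{p,q}$. Every orbit closure contains such a point, so the $\Gamma$-translates of these neighborhoods cover $M$. In particular $M$ is flat, and the theorem quoted above completes the proof of Theorem \ref{thm:global}.

\end{document}
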